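# Dream principalization and resolution of singularities in characteristic $p>P(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theorem on canonical weighted centres to positive characteristic. Let $k$ be a perfect field of characteristic $p>2^{2^{4n+6}}$. Every nonzero proper ideal on a smooth $n$-dimensional $k$-variety has a canonical weighted centre, and blowing it up strictly improves an invariant. This gives a memoryless functorial principalization by tame stacks, and hence log resolution and resolution of singularities by schemes. The bound on $p$ depends only on the dimension.

## 1. Introduction

### 1.1. Known results

In characteristic zero, resolution is Hironaka's theorem [Hi]. Abramovich–Temkin–Włodarczyk [ATW] and McQuillan [McQ] found a memoryless, or "dream", algorithm. An ideal has a unique admissible centre $[x_1^{d_1},\dots,x_e^{d_e}]$ with lexicographically maximal multiorder and maximal support, and the multiorder drops after the weighted blow-up. Temkin [T1] proved this for regular $\mathbb Q$-schemes with enough derivations. For excellent $\mathbb Q$-schemes it is in [McQ, T2].

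This theorem fails in every characteristic $p>0$. The Whitney umbrella $x^p+zy^p$ has multiorder $(p,p+1,p+1)$ at each closed point of the $z$-axis and $(p,p)$ at its generic point. This is Włodarczyk's example, quoted for $p=2$ in [T1].

The best established results in characteristic $p$ that I know are these.

* Abramovich, Quek and Schober [AQS] give a weighted algorithm for curves on surfaces.
* Resolution of threefolds and principalization on regular threefolds are due to Abhyankar [Ab] and Cossart–Piltant [CP].
* In higher dimension, resolution exists when $p$ is large in terms of both the dimension **and the degrees of the equations** (Eklof [Ek]; Bierstone–Grigoriev–Milman–Włodarczyk [BGMW]).

Resolution in all characteristics has been announced by other methods, for example in [Hu, FH]. I neither use nor assess those announcements.

### 1.2. New results

Fix $n\ge1$ and a perfect field $k$ of characteristic
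$$p>P(n):=2^{2^{4n+6}}.$$
Put $D=3n+2$. In §3 we choose real numbers $p>\theta_1>\dots>\theta_D=1$ depending only on $n$. We replace the lexicographic order by the cost
$$\Phi(w)=\theta_1w_1+\theta_2w_2+\cdots\qquad(w_1\ge w_2\ge\dots\ge0).$$

An *orbifold* is a separated equidimensional stack $\mathcal X=[U/T]$ with generically trivial stabilizers, where $U$ is a smooth $k$-scheme of finite type and $T$ is a split torus. Smooth varieties are orbifolds.

A *weighted centre* of rational type $w=(w_1\ge\dots\ge w_e>0)$ is a family of ideals $\mathcal F^c$, $c\in\mathbb Q$, that are trivial off a nonempty smooth closed substack $V$, the *support*. Over $\bar k$, smooth-locally along $V$, we require
$$\mathcal F^c=(x^\alpha:w\cdot\alpha\ge c),$$
where $x_1,\dots,x_e$ are part of a coordinate system and define $V$. In the notation of [T1] this is $[x_1^{1/w_1},\dots,x_e^{1/w_e}]$. The centre is *admissible* for an ideal $I$ if $I\subset\mathcal F^1$.

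Given an integer $N>0$ with all $Nw_i\in\mathbb Z$, put
$$B=\operatorname{Spec}_U\bigoplus_{j\in\mathbb Z}\mathcal F^{j/N}s^{-j}.$$
Let $B_+$ be the complement of the zero locus of the summands with $j>0$. The *weighted blow-up* is $\mathcal X'=[B_+/(T\times\mathbb G_m)]$. It is an orbifold, proper over $\mathcal X$, and isomorphic to $\mathcal X$ away from $V$ [QR]. The *transform* of $I\subset\mathcal F^1$ is $I'=s^{-N}I\mathcal O_{B_+}$.

**Theorem A.** Let $\mathcal X$ be an orbifold of dimension at most $n$, and let $I$ be an ideal with $V(I)$ nonempty and nowhere dense.

1. The cost $\Phi$ attains a minimum $\rho(\mathcal X,I)$ on the types of admissible centres. Exactly one minimizing centre $\mathcal F(I)$ has a support containing the supports of all minimizing centres.
2. Let $\mathcal Y\to\mathcal X$ be a smooth morphism from an orbifold of dimension at most $n$. If its image meets the support of $\mathcal F(I)$, then $\mathcal F(I\mathcal O_{\mathcal Y})=\mathcal F(I)\mathcal O_{\mathcal Y}$.
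3. For the weighted blow-up of $\mathcal F(I)$, with any allowed $N$, we have $\rho(\mathcal X',I')>\rho(\mathcal X,I)$. Here $\rho=\infty$ for the unit ideal.
4. The set of values of $\rho$ contains no infinite strictly increasing sequence.

**Theorem B.** Repeatedly blow up the canonical centre and transform the ideal, each time using the least $N$ for which all $Nw_i$ are even integers. After finitely many steps the transform is the unit ideal. The pullback of $I$ then defines a divisor with simple normal crossings support. The sequence is trivial off $V(I)$. Up to trivial steps, it commutes with smooth morphisms between orbifolds of dimension at most $n$.

**Theorem C.** Let varieties be integral, separated and of finite type over $k$.

1. Let $I\neq0$ be an ideal on a smooth variety $X$ of dimension at most $n$. There is a projective birational morphism $Y\to X$, an isomorphism off $V(I)$, such that $Y$ is smooth and $I\mathcal O_Y$ defines a divisor with simple normal crossings support.
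2. Every closed subvariety $Z$ of such an $X$ has a projective resolution that is an isomorphism over the smooth locus of $Z$.
3. Every variety of dimension at most $n-1$ admits a proper birational morphism from a smooth variety.

There is no restriction on degrees or multiplicities, which may be divisible by any power of $p$. Nothing is claimed for $p\le P(n)$, and I have not optimized $P(n)$.

### 1.3. Method and credits

The ratios $\theta_i/\theta_{i+1}$ are large in terms of the dimension, but smaller than $p$. For $x^p+zy^p$, raising the weight of $z$ by $t$ lets us lower the weight of $y$ by only $t/p$. This exchange pays in the lexicographic order, but it does not pay for $\Phi$.

The main new ingredient is Theorem 3.1. It says that when monomial valuations degenerate, or disagree with each other, a cheaper monomial valuation dominates their limit. The gain is linear in the size of the defect. Inseparability loses only $O(1/p)$ times the defect, with constants depending only on the dimension.

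Optimizing a convex cost is inspired by Kempf [Ke]. Step 2 in §3 is a one-variable Cartier operator, in the spirit of [Ax]. Eliminating a variable in place of maximal contact goes back to Villamayor [Vi], and removing $q$-th powers from $z^q-F$ is classical. Proving improvement on the weighted normal cone follows Włodarczyk [Wł]; see also [QR, Abr, Br]. Torus quotients are used as in [Wł, AQS]. The substantial outside results that we use are Artin approximation and, for Theorem C only, Bergh's destackification.

## 2. Monomial valuations

Let $L$ be a field and $A=L[[\xi_1,\dots,\xi_m]]$, with maximal ideal $\mathfrak m$. *Coordinates* means a regular system of parameters. For coordinates $X$ and $w\in\mathbb R_{\ge0}^m$, the *monomial valuation* $v=\langle X;w\rangle$ is
$$v\Big(\sum c_\alpha X^\alpha\Big)=\min\{w\cdot\alpha:c_\alpha\ne0\}.$$
Put $F^c=\{g:v(g)\ge c\}$. The *type* of $v$ is $w$ arranged in decreasing order. It depends only on $v$, because for $c>0$ the image of $F^c$ in $\mathfrak m/\mathfrak m^2$ has dimension $\#\{i:w_i\ge c\}$. The *pullback* of $v$ to $A[[t]]$ is $\langle X,t;w,0\rangle$.

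We often use the following observation. If $\mu$ is a monomial valuation on a power series ring, and $h_i$ are series without constant term with $\mu(h_i)\ge w_i$, then $\mu(g(h))\ge v(g(X))$.

**Lemma 2.1.** If $v=\langle X;w\rangle$, and $x$ are coordinates with $v(x_i)\ge w_i$ for all $i$, then $v=\langle x;w\rangle$.

*Proof.* The automorphism $\sigma:X_i\mapsto x_i$ satisfies $\sigma F^c\subset F^c$. The chain $F^c\subset\sigma^{-1}F^c\subset\cdots$ stabilizes, so $\sigma F^c=F^c$. ∎

**Lemma 2.2.** Let a group $\Gamma$ act on $A$, multiplying each $\xi_i$ by a character $\Gamma\to L^\times$. A $\Gamma$-invariant monomial valuation can be written as $\langle X;w\rangle$ with each $X_i$ an eigenvector.

*Proof.* The eigencomponents of an element of $F^c$ lie in $F^c+\mathfrak m^j$ for all $j$, hence in $F^c$. Choose an eigenbasis of $\mathfrak m/\mathfrak m^2$ adapted to the flag formed by the images of the $F^c$, $c>0$. Lift it to eigenvectors $X_i\in F^{w_i}\cap\mathfrak m$ and apply Lemma 2.1. ∎

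For example, let $L$ be infinite, and suppose that the ideals $F^c$ of a monomial valuation on $L[[\xi,t]]$ are extended from $L[[\xi]]$. Apply the lemma to scaling of the variables $t$. The coordinates of degree one in $t$ do not lie in $(\xi)$, so they have weight zero, and the valuation is a pullback. Thus a weighted centre induces a monomial valuation at each point of its support on any smooth cover.

Hasse derivatives in coordinates $x$ are defined by $g(x+\epsilon)=\sum_\alpha(\partial_x^{(\alpha)}g)\,\epsilon^\alpha$.

**Lemma 2.3.** Let $v=\langle X;w\rangle$ with $w_1\ge\dots\ge w_m$, and let $x$ be any coordinates.

(a) We have $v(\partial_x^{(\alpha)}g)\ge v(g)-w_1|\alpha|$.

(b) If $\gamma\ge0$ and $v(x_i)\ge w_i-\gamma$ for all $i$, then
$$v(\partial_x^{(\alpha)}g)\ge v(g)-\sum_i\alpha_i(w_i+2m\gamma).$$

(c) Let $L$ be perfect of characteristic $p$, and let $q$ be a power of $p$. Every $A^q$-linear map $S:A\to A$ satisfies $v(Sg)\ge v(g)-(q-1)\sum w_i$.

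*Proof.* Put $\Xi_j=X_j(x+\epsilon)-X_j(x)\in(\epsilon)A[[\epsilon]]$. Extend $v$ by giving $\epsilon_i$ the weight $w_1$ in (a), and the weight $w_i+2m\gamma$ in (b). It suffices to show $v(\Xi_j)\ge w_j$, because then $v(g(x+\epsilon))\ge v(g)$. In (a) this is clear.

For (b), Taylor's formula in the coordinates $X$ gives
$$\epsilon=M\Xi+Q(\Xi),\qquad M_{ij}=\frac{\partial x_i}{\partial X_j},\qquad Q_i(\Xi)=\sum_{|\beta|\ge2}(\partial_X^{(\beta)}x_i)\,\Xi^\beta .$$
We have $v(M_{ij})\ge w_i-w_j-\gamma$, and $\det M$ is a unit. By Cramer's rule,
$$v((M^{-1})_{ji})\ge w_j-w_i-(m-1)\gamma .$$
The vector $\Xi$ is the $\epsilon$-adic limit of the iteration $\Xi\mapsto M^{-1}(\epsilon-Q(\Xi))$ started at $0$. This iteration preserves the inequalities $v(\Xi_j)\ge w_j+m\gamma$. Indeed, they imply $v(\epsilon_i-Q_i(\Xi))\ge w_i+(2m-1)\gamma$, and we then apply the bound on $M^{-1}$.

For (c), write $g=\sum g_\beta^qX^\beta$ with $0\le\beta_i<q$. Then $v(g_\beta^q)\ge v(g)-(q-1)\sum w_i$ and $Sg=\sum g_\beta^qS(X^\beta)$. ∎

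## 3. The degeneration theorem

Put
$$C=(8D)^{D+1},\qquad c_m=(8D)^{-m}.$$
Call a tuple $(\theta_1,\dots,\theta_m)$ with $m\le D$ *steep* if, for all $i$,
$$1\le\theta_i<p,\qquad\theta_i\ge C(\theta_{i+1}+\dots+\theta_m)^2 .$$
Initial and final segments of a steep tuple are steep.

There is a steep tuple of length $D$ with $\mathbb Q$-linearly independent entries. Take $\theta_D=1$, and choose $\theta_i\in[4C\theta_{i+1}^2,5C\theta_{i+1}^2]$ independent of the later entries. Then
$$\theta_1\le(5C)^{2^{D-1}}\le(8D)^{(D+2)2^{D-1}}\le P(n),$$
since $(3n+4)\log_2(24n+16)\le2^{n+5}$.

For a steep tuple and $w\in\mathbb R^m_{\ge0}$, let $\Phi(w)$ be $\sum\theta_iw_i$ computed after sorting $w$ decreasingly. This is the maximum of $\sum\theta_iw_{\pi(i)}$ over all permutations $\pi$. Hence $\Phi$ is convex and strictly increasing in each weight. Put $\Phi(\langle X;w\rangle)=\Phi(w)$.

In this section $K$ is an algebraically closed field of characteristic $p$, and $R$ is a valuation ring of $K$, possibly $K$ itself. Its residue field $\kappa$ is algebraically closed. A bar denotes the reduction $R[[\xi]]\to\kappa[[\xi]]$, where $\xi=(\xi_1,\dots,\xi_m)$.

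By *$R$-coordinates* we mean $m$ series in $R[[\xi]]$ without constant terms, whose linear parts form a matrix in $\mathrm{GL}_m(R)$. Their Hasse derivatives preserve $R[[\xi]]$ and commute with reduction. All coordinates of $\kappa[[\xi]]$ lift to $R$-coordinates.

Let $(v_l)$ be a finite nonempty family of monomial valuations on $K[[\xi]]$, all of the same type $w=(w_1\ge\dots\ge w_m)$. Note that they are trivial on $K$. Put $v=\min_lv_l$. The *defect* of the family is
$$\gamma=\min\{a\ge0:\text{ some }R\text{-coordinates }x\text{ satisfy }v(x_i)\ge w_i-a\text{ for all }i\}.$$
The minimum exists because $v$ takes only finitely many values below $w_1$. Clearly $\gamma\le w_1$. If $\gamma=0$, Lemma 2.1 gives $R$-coordinates $x$ with $v_l=\langle x;w\rangle$ for every $l$.

A monomial valuation $\nu$ on $\kappa[[\xi]]$ *dominates* the family if
$$\nu(\bar g)\ge v(g)\qquad\text{for all }g\in R[[\xi]].$$

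**Theorem 3.1.** For every steep tuple of length $m$, there is a dominating monomial valuation $\nu$ with
$$\Phi(\nu)\le\Phi(w)-c_m\gamma .$$

*Proof.* If $\gamma=0$, take $\nu=\langle\bar x;w\rangle$. This covers $m=1$. We argue by induction on $m$, assuming $m\ge2$ and $\gamma>0$. Put
$$\Theta=\theta_2+\dots+\theta_m,\qquad\delta=c_m\gamma/\Theta .$$
Then $0<\delta\le\gamma/2\le w_1/2$.

We first record a *truncation rule*: if $\langle t;u\rangle$ dominates, then it still dominates after each $u_i$ is replaced by $\min(u_i,w_1)$. To see this, lift $t$ to $R$-coordinates and let $t^\alpha$ occur in $\bar g$. Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ is supported on the indices with $u_i>w_1$ and $\alpha''$ on the others. Then $t^{\alpha''}$ occurs in $\partial_t^{(\alpha')}\bar g$. Domination and Lemma 2.3(a) give $u\cdot\alpha''\ge v(g)-w_1|\alpha'|$, which proves the rule.

Write $\operatorname{ord}$ for the order at the origin.

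**Case I: $v(h)\le(w_1-\delta/2)\operatorname{ord}\bar h$ for all $h\in R[[\xi]]$ with $\bar h\ne0$.**

Choose $R$-coordinates $x$ realizing $\gamma$, and put
$$u_i=\min(w_1-\delta/2,\ w_i+2m\gamma).$$
Let $\bar x^\alpha$ occur in $\bar g$. Write $\alpha=\alpha'+\alpha''$, where $\alpha'$ is supported on the indices with $u_i<w_1-\delta/2$ and $\alpha''$ on the others. The reduction of $h=\partial_x^{(\alpha')}g$ contains $\bar x^{\alpha''}$, so it has order at most $|\alpha''|$. By Lemma 2.3(b) and the case hypothesis,
$$v(g)\le v(h)+u\cdot\alpha'\le u\cdot\alpha .$$
So $\langle\bar x;u\rangle$ dominates. The vector $u$ is decreasing and $Cc_m\ge8D$. Therefore
$$\Phi(w)-\Phi(u)\ge\theta_1\delta/2-2D\Theta\gamma\ge2D\Theta\gamma\ge c_m\gamma .$$

**Case II: some $h\in R[[\xi]]$ has $a=\operatorname{ord}\bar h<\infty$ and $v(h)>a(w_1-\delta/2)$.**

Units have value zero, so $a\ge1$.

*Step 1. A projection.* Write $v_l=\langle X^l;w\rangle$. Since $\kappa$ is infinite, a linear change over $R$ gives $R$-coordinates $(z,y)$, with $y=(y_2,\dots,y_m)$, such that $\bar h(z,0)$ has order $a$ and $(\partial X^l_1/\partial z)(0)\ne0$ for all $l$.

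Then $X_1^l$ is a unit times $z-\varphi_l$, for some $\varphi_l\in(y)K[[y]]$. For $i\ge2$ put $Y_i^l=X_i^l(\varphi_l,y)$. Since $Y_i^l\equiv X_i^l$ modulo $X_1^l$, we have $v_l(Y^l_i)\ge w_i$. Lemma 2.1 gives
$$v_l=\langle z-\varphi_l,\,Y^l;\,w\rangle. \tag{1}$$

The restrictions $v'_l$ of the $v_l$ to $K[[y]]$ are therefore monomial of type $(w_2,\dots,w_m)$. Let $\gamma'\le w_1$ be their defect. Changing only the coordinates $y$, we may assume
$$v(y_i)\ge w_i-\gamma'\qquad(2\le i\le m). \tag{2}$$
Apply the induction hypothesis with the steep tuple $(\theta_2,\dots,\theta_m)$. The family $(v_l')$ is dominated by some $\nu'=\langle t;u\rangle$ on $\kappa[[y]]$, where $u_2\ge\dots\ge u_m$ and
$$\sum_{i\ge2}\theta_iu_i\le\sum_{i\ge2}\theta_iw_i-c_{m-1}\gamma'. \tag{3}$$

*Step 2. A purely inseparable equation.* Let $q$ be a large power of $p$, and write $2q-1=ab+r$ with $0\le r<a$. By Lucas's theorem, $\binom{i}{q-1}$ is $1$ modulo $p$ if $i\equiv-1\pmod q$, and is $0$ otherwise. Hence
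$$\partial_z^{(q-1)}(z^rh^b)=G(z^q,y)$$
for some $G\in R[[Z,y]]$. The element $(\partial G/\partial Z)(0)$ is the coefficient of $z^{2q-1}$ in $z^rh(z,0)^b$. Its reduction is nonzero, so it is a unit of $R$.

Lemma 2.3(a) gives $v(G(z^q,y))\ge b\,v(h)-(q-1)w_1$. After division by $q$, the right side tends to $2v(h)/a-w_1>w_1-\delta$. Fix $q$ so large that $v(G(z^q,y))\ge q(w_1-\delta)$.

This value is positive, so $G(0)=0$. By the formal implicit function theorem over $R$, the series $G$ is a unit times $Z-F(y)$, with $F\in(y)R[[y]]$. Put
$$f=z^q-F(y).$$
Then $v(f)\ge q(w_1-\delta)$. Since $f=(z-\varphi_l)^q-(F-\varphi_l^q)$, we obtain
$$v_l(F-\varphi_l^q)\ge q(w_1-\delta)\qquad\text{for all }l. \tag{4}$$

*Step 3. The defect is visible on the base.* Define an operator on $K[[y]]$ by
$$\pi(g)=\partial_y^{(q-1,\dots,q-1)}\big((y_2\cdots y_m)^{q-1}g\big).$$
It retains exactly the monomials of $g$ whose exponents are all divisible by $q$. So $\pi(\varphi_l^q)=\varphi_l^q$. Since $R$ is perfect, $\pi(F)=\varphi^q$ for some $\varphi\in(y)R[[y]]$.

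The derivative in the definition of $\pi$ is linear over $q$-th powers. Lemma 2.3(c) and (2) therefore give
$$v_l(\pi g)\ge v_l(g)-(q-1)(m-1)\gamma'.$$
Apply this to $g=F-\varphi_l^q$. By (4), $v_l(\varphi-\varphi_l)\ge w_1-\delta-(m-1)\gamma'$. The $R$-coordinates $(z-\varphi,y)$ now show that $\gamma\le\delta+(m-1)\gamma'$. Since $\delta\le\gamma/2$,
$$\gamma'\ge\gamma/(2D). \tag{5}$$

*Step 4. Removing $q$-th powers.* Put
$$\eta=\delta+2D\gamma'/p,\qquad\lambda=w_1-\eta .$$
Then $0<\lambda<w_1$, because $p>8D$. We claim that
$$\bar F=\psi^q+H\qquad\text{with }\psi\in(t)\kappa[[t]]\text{ and }\nu'(H)\ge q\lambda. \tag{6}$$

For $0<|\alpha|<q$, the operator $\partial_y^{(\alpha)}$ kills $\varphi_l^q$. Apply Lemma 2.3(b) to $F-\varphi_l^q$, using (2) and (4). Then apply domination to $\partial_y^{(\alpha)}F\in R[[y]]$. We get
$$\nu'(\partial_y^{(\alpha)}\bar F)\ge q(w_1-\delta)-\sum_j\alpha_j\big(w_j+2(m-1)\gamma'\big). \tag{7}$$

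Fix an index $i$. Extend $\nu'$ to a new variable $\tau$ of weight $u_i+2D\gamma'$. For $g\in\kappa[[t]]$, let $g^*$ be the result of substituting $t_i+\tau$ for $t_i$. The series $\Delta_j=\bar y_j^{\,*}-\bar y_j$ is divisible by $\tau$. By (2) and domination,
$$\nu'(\Delta_j)\ge\nu'(\bar y_j)+2D\gamma'\ge w_j+2(m-1)\gamma'.$$
Consider the Taylor expansion
$$\bar F^*=\sum_\alpha(\partial_y^{(\alpha)}\bar F)\,\Delta^\alpha .$$
By (7), the terms with $0<|\alpha|<q$ have value at least $q(w_1-\delta)$. The term $\alpha=0$ does not involve $\tau$. The terms with $|\alpha|\ge q$ are divisible by $\tau^q$. So every monomial of $\bar F^*$ whose $\tau$-exponent lies strictly between $0$ and $q$ has weight at least $q(w_1-\delta)$.

Now suppose that $t^\beta$ occurs in $\bar F$ and $q\nmid\beta_i$. Let $q'\le q/p$ be the largest power of $p$ dividing $\beta_i$. Since $\binom{\beta_i}{q'}\not\equiv0\pmod p$, the monomial $t^\beta t_i^{-q'}\tau^{q'}$ occurs in $\bar F^*$. Hence
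$$u\cdot\beta\ge q(w_1-\delta)-2Dq'\gamma'\ge q\lambda .$$
The index $i$ was arbitrary, and the remaining monomials of $\bar F$ sum to a $q$-th power. This proves (6).

*Step 5. A dominating valuation.* Let $\sigma=\langle z-\psi,\,t;\,\lambda,\,u\rangle$ on $\kappa[[z,y]]$. It restricts to $\nu'$. By (6), $\bar f=(z-\psi)^q-H$ satisfies $\sigma(\bar f)\ge q\lambda$.

Let $g\in R[[z,y]]$. Since $g^q\in R[[z^q,y]]=R[[f,y]]$, there is a unique expansion
$$g^q=\sum_{j\ge0}A_jf^j,\qquad A_j\in R[[y]].$$
Fix $l$, and write $g=\sum g_i(z-\varphi_l)^i$ with $g_i\in K[[y]]$. Substituting $(z-\varphi_l)^q=f+(F-\varphi_l^q)$ gives
$$A_j=\sum_{i\ge j}\binom ij g_i^q\,(F-\varphi_l^q)^{i-j}.$$
By (4) we have $v_l(F-\varphi_l^q)\ge q\lambda$. Also $v_l(g_i)\ge0$ and $\lambda<w_1$. Using (1), we find
$$v_l(A_j)+jq\lambda\ \ge\ q\min_i\big(v_l(g_i)+i\lambda\big)\ \ge\ \frac{q\lambda}{w_1}\min_i\big(v_l(g_i)+iw_1\big)=\frac{q\lambda}{w_1}\,v_l(g).$$
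This holds for all $l$, and $\nu'$ dominates the restricted family. Therefore
$$q\,\sigma(\bar g)\ge\min_j\big(\nu'(\bar A_j)+jq\lambda\big)\ge\frac{q\lambda}{w_1}\,v(g).$$
So $(w_1/\lambda)\sigma$ dominates. The truncation rule gives a dominating $\nu$ with decreasing weights
$$\big(w_1,\ \min(w_1,u_2w_1/\lambda),\ \dots,\ \min(w_1,u_mw_1/\lambda)\big).$$

*Step 6. The cost.* The first weight is exactly $w_1$, so no loss is multiplied by $\theta_1$. For $i\ge2$ we have $\min(w_1,u_iw_1/\lambda)\le u_i+\eta$. This is clear if $u_i\ge\lambda$, and otherwise it follows from $u_iw_1/\lambda=u_i+(u_i/\lambda)\eta$. By (3),
$$\Phi(w)-\Phi(\nu)\ge c_{m-1}\gamma'-\Theta\eta=\Big(c_{m-1}-\frac{2D\Theta}{p}\Big)\gamma'-c_m\gamma .$$
Since $p>\theta_1\ge C\Theta$, the bracket is at least $c_{m-1}/2=4Dc_m$. By (5), the right side is at least $2c_m\gamma-c_m\gamma=c_m\gamma$. ∎

## 4. The optimal valuation of a formal ideal

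In §§4–5 the field $k$ is algebraically closed. We fix the $\mathbb Q$-independent steep tuple of length $D$ constructed in §3. In $m\le D$ variables we use its first $m$ entries.

A monomial valuation $v$ is *admissible* for $I\subset k[[\xi_1,\dots,\xi_m]]$ if $v(g)\ge1$ for all $g\in I$. Put
$$\rho(I)=\inf\{\Phi(v):v\text{ is admissible for }I\}.$$
This is finite exactly when $I$ is proper. An admissible $v$ with $\Phi(v)=\rho(I)$ is called *optimal*. We use three tools.

**Specialization.** Let $J\subset R[[\xi]]$ be an ideal, and let $v$ be admissible for $JK[[\xi]]$, with defect $\gamma$. Theorem 3.1 gives a valuation $\nu$, admissible for $\bar J$, with
$$\rho(\bar J)\le\Phi(\nu)\le\Phi(v)-c_m\gamma. \tag{8}$$

**Places.** Let $K\supset k$ be algebraically closed. Every local $k$-subalgebra of $K$ with residue field $k$ is dominated by a valuation ring of $K$ with residue field $k$. This is the usual extension theorem for places.

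**Ultraproducts.** Let $\mathcal U$ be an ultrafilter on a set $\Sigma$, and put $K=k^\Sigma/\mathcal U$. This field is algebraically closed. A family of series $g_j\in k[[\xi]]$, $j\in\Sigma$, defines a series $g\in K[[\xi]]$ coefficient by coefficient. This construction respects ring operations and substitution.

Suppose that $\langle X_j;w^{(j)}\rangle(g_j)\ge1$ for all $j$, and that the $w^{(j)}$ are bounded. Put $w=\lim_{\mathcal U}w^{(j)}$. Then $\langle X;w\rangle(g)\ge1$. Indeed, if $w\cdot\alpha<1$, then $w^{(j)}\cdot\alpha<1$ for $\mathcal U$-almost all $j$, so the coefficient of $X^\alpha$ in $g$ vanishes.

**Proposition 4.1.** Let $I$ be a proper ideal, and assume that all rings below have at most $D$ variables.

(a) There is a unique optimal valuation for $I$. Its type is rational and is determined by $\rho(I)$.

(b) For extra variables $t$, the optimal valuation of $Ik[[\xi,t]]$ is the pullback of that of $I$. In particular $\rho$ is unchanged.

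(c) If $I\subset k[[\xi,s]]$, then $\rho(I|_{s=0})\le\rho(I)$.

(d) The values of $\rho$ contain no infinite strictly increasing sequence.

*Proof.* (a) Take a sequence of admissible valuations whose costs tend to $\rho(I)$. A nonprincipal ultrafilter gives a valuation of cost $\rho(I)$ that is admissible for $IK[[\xi]]$. Choose a valuation ring $R\supset k$ of $K$ with residue field $k$. Applying (8) to $IR[[\xi]]$ gives an optimal valuation over $k$.

Let $\langle X;w\rangle$ be any optimal valuation, with $w$ decreasing. Then $w$ minimizes $\sum\theta_iu_i$ on the polyhedron
$$u_1\ge\dots\ge u_m\ge0,\qquad\alpha\cdot u\ge1\ \text{ for all }X^\alpha\text{ occurring in elements of }I. \tag{9}$$
By Dickson's lemma finitely many of these inequalities suffice. The minimizing face is bounded and has rational vertices. By $\mathbb Q$-independence, distinct rational vectors have distinct values of $\sum\theta_iu_i$. So the face is a single rational point, and this point is determined by $\rho(I)$.

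Two optimal valuations therefore have the same type. Apply Theorem 3.1 to the pair, with $R=K=k$. The dominating valuation is admissible for $I$, so optimality forces $\gamma=0$. Hence the two valuations are equal.

(b) By uniqueness, the optimal valuation of $Ik[[\xi,t]]$ is invariant under scaling of $t$. By Lemma 2.2, it is monomial in coordinates of $k[[\xi]]$ together with coordinates of degree one in $t$. Setting the weights of the latter to zero preserves admissibility. So these weights are already zero, and (b) follows.

(c) Choose $R\supset k$ with residue field $k$, and a nonzero element $\tau$ of its maximal ideal. Let $J$ be generated by the series $g(\xi,\tau s)$, $g\in I$. Over $K$, it differs from the extension of $I$ by an automorphism. Its reduction is $(I|_{s=0})k[[\xi,s]]$. Apply (8) and (b).

(d) Suppose that $0<\rho(I_1)<\rho(I_2)<\cdots$. By (b) we may assume $m=D$. By linear programming duality, the minimum in (9) is unchanged if we keep the ordering inequalities and only $D$ suitable inequalities $\alpha\cdot u\ge1$, repetitions allowed. For $I_j$, denote their exponents by $\alpha^{j,1},\dots,\alpha^{j,D}$.

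Dickson's lemma in $\mathbb N^{D^2}$ gives $i<j$ with $\alpha^{i,l}\le\alpha^{j,l}$ componentwise for all $l$. The polyhedron of these inequalities for $j$ then contains the one for $i$. So $\rho(I_j)\le\rho(I_i)$, a contradiction. ∎

## 5. The canonical centre on a smooth scheme

Let $X$ be a smooth $k$-scheme of finite type and dimension at most $D$, with an ideal $I$. "Point" means closed point. Write $\rho_P(I)=\rho(I\widehat{\mathcal O}_{X,P})$. By Proposition 4.1(b), this number and the optimal valuation are compatible with smooth morphisms between such schemes.

Suppose that $X=\operatorname{Spec}A$ has an étale map $x:X\to\mathbb A^m$. There is a Taylor homomorphism $A\to A[[\xi]]$ lifting the identity, with $x_i\mapsto x_i+\xi_i$. So a $k$-homomorphism $A\to R$ turns $I$ into an ideal $J\subset R[[\xi]]$. Its extensions to $K[[\xi]]$ and to the power series over the residue field are the completed stalks of $I$ at the corresponding geometric points.

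**Proposition 5.1.** For every real $r$, the set $\Sigma=\{P:\rho_P(I)\le r\}$ is Zariski closed. Consequently $\rho_P(I)$ attains a minimum.

*Proof.* Let $o$ lie in the closure of $\Sigma$. We may assume that $X=\operatorname{Spec}A$ has étale coordinates. Choose an ultrafilter $\mathcal U$ on $\Sigma$ containing the traces of all neighbourhoods of $o$.

Evaluation gives a map $A\to K=k^\Sigma/\mathcal U$, which factors through $\mathcal O_{X,o}$. Choose a valuation ring $R$ of $K$, with residue field $k$, dominating the image of $\mathcal O_{X,o}$. Let $J\subset R[[\xi]]$ be the resulting ideal. The ultraproduct of the optimal valuations at the points of $\Sigma$ is admissible for $JK[[\xi]]$ and has cost at most $r$. Now (8) gives $\rho_o(I)\le r$.

The last assertion follows because $X$ is noetherian. ∎

Now let $X$ be affine of dimension $m<D$, with étale coordinates $x$. Let $w$ be rational, with $w_1\ge\dots\ge w_e>0$, $e\ge1$, and $w_i=0$ for $i>e$. Put $V=V(x_1,\dots,x_e)$, and assume $I\subset(x^\alpha:w\cdot\alpha\ge1)$. Let $a_i=Nw_i$ be integers. Then
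$$B=\operatorname{Spec}\mathcal O_X[s,x_1',\dots,x_e']/(x_i-s^{a_i}x_i'),\qquad I'=s^{-N}I\mathcal O_B .$$
The scheme $B$ is étale over $\mathbb A^{m+1}$. Its divisor $B_0=\{s=0\}$ is $V\times\mathbb A^e$. Put $I_0=I'|_{B_0}$. The group $\mathbb G_m$ acts on $B_0$ with weights $a_i$ and preserves $I_0$.

**Proposition 5.2.** Let $o\in V$, and suppose that $\langle x-x(o);w\rangle$ is optimal for $I$ at $o$.

(a) Every point $P\in B_+$ over $o$ satisfies $\rho_P(I')>\Phi(w)$.

(b) In some neighbourhood of $o$, every point $P\notin V$ satisfies $\rho_P(I)>\Phi(w)$.

*Proof.* We may assume $x(o)=0$.

*Step 1. The valuation $\langle x;w\rangle$ is optimal for $I_0$ at the vertex $(o,0)$.* Identify the completed local ring there with $k[[x]]$ by $x_i'\mapsto x_i$. Write each $g\in I$ as $g_0+g_+$, where $g_0$ is homogeneous of weight $1$, and $g_+$ has value at least $1+1/N$. The series $g_0$ generate the completed stalk of $I_0$.

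The optimal valuation of $I_0$ is unique, hence invariant under $k^\times$. By Lemma 2.2 it is $\langle X;u\rangle$ for homogeneous coordinates $X$. Number them so that $X_i$ has degree $a_i$. Then $\langle X;w\rangle=\langle x;w\rangle$ by Lemma 2.1.

For small $\varepsilon>0$, the valuation $\langle X;(1-\varepsilon)w+\varepsilon u\rangle$ is at least $1$ on every $g_0$ and every $g_+$. So it is admissible for $I$. Optimality for $I$ and convexity give
$$\Phi(w)\le(1-\varepsilon)\Phi(w)+\varepsilon\Phi(u).$$
Hence $\Phi(u)\ge\Phi(w)$. Since $\langle x;w\rangle$ is admissible for $I_0$, it is optimal.

*Step 2. If $P=(o,b)\in B_0$ and $b\ne0$, then $\rho_P(I_0)>\Phi(w)$.* Suppose not. Choose $R\supset k$ with residue field $k$, and a nonzero element $\tau$ of its maximal ideal. The $R$-point
$$Q=(o,\ \tau^{a_1}b_1,\dots,\tau^{a_e}b_e)$$
reduces to the vertex. Over $K$, it lies in the orbit of $P$. Let $J\subset R[[\xi]]$ be the Taylor ideal of $I_0$ at $Q$, and let $v$ be the optimal valuation of $JK[[\xi]]$. By our assumption and Step 1,
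$$\Phi(v)\le\rho_P(I_0)\le\Phi(w)=\rho(\bar J).$$
By (8), the defect of $v$ is zero. So $v=\langle Y;u\rangle$ for $R$-coordinates $Y$ and a decreasing vector $u$.

The valuation $\langle\bar Y;u\rangle$ is admissible for $\bar J$ and has cost at most $\rho(\bar J)$. By Step 1 and uniqueness, it equals $\langle\xi;w\rangle$. Thus $u=w$ and $(\bar Y_1,\dots,\bar Y_e)=(\xi_1,\dots,\xi_e)$. In particular,
$$\det\big((\partial Y_i/\partial\xi_j)(0)\big)_{i,j\le e}\ne0. \tag{10}$$

On the other hand, consider the action and the projection $B_0\times\mathbb G_m\to B_0$ over $K$. Both are smooth, and they pull $I_0$ back to the same ideal. By Proposition 4.1(a,b), they pull $v$ back to the same valuation at $(Q,1)$. Hence they pull the ideal $\{v>0\}=(Y_1,\dots,Y_e)$ back to the same ideal. It follows that $Y_1,\dots,Y_e$ vanish on the formal orbit
$$\xi_i=\big((1+t)^{a_i}-1\big)\tau^{a_i}b_i\quad(i\le e),\qquad\xi_i=0\quad(i>e).$$
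By (10), the series $Y_1,\dots,Y_e,\xi_{e+1},\dots,\xi_m$ are coordinates. They all vanish on this formal curve, so the curve is constant. This contradicts $b\ne0$.

*Step 3.* The points of $B_+$ over $o$ are exactly the points considered in Step 2. At such a point, Proposition 4.1(c) gives $\rho_P(I')\ge\rho_P(I_0)$. This proves (a).

By Proposition 5.1, the locus $\{\rho(I')\le\Phi(w)\}$ is closed in $B_+$. It is also $\mathbb G_m$-invariant. Its image in $X$ is closed, because the quotient $B_+/\mathbb G_m$ is projective over $X$. By (a), this image misses $o$. Over $X\setminus V$, the map $B_+\to X$ is smooth and surjective, and $I'$ is the pullback of $I$. This proves (b). ∎

**Theorem 5.3.** Suppose that $\dim X<D$, and that $V(I)$ is nonempty and nowhere dense. Put
$$\rho_0=\min_P\rho_P(I),\qquad Z=\{P:\rho_P(I)=\rho_0\}.$$
There is a weighted centre $\mathcal F$ with support $Z$ that induces the optimal valuation at every point of $Z$. It is admissible, and $\rho_P(I')>\rho_0$ at every point $P$ of $B_+$.

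*Proof.* By Proposition 4.1(a), the optimal valuations at all points of $Z$ have the same rational type $w$. It is nonzero because the stalks of $I$ are nonzero.

Let $o\in Z$, and let $g_l$ be generators of $I$ near $o$. Let $S$ be the finite set of minimal exponents with $w\cdot\alpha\ge1$. The polynomial system
$$g_l=\sum_{\alpha\in S}b_{l\alpha}\,x^\alpha,$$
in the unknowns $x_i$ and $b_{l\alpha}$, has a solution in $\widehat{\mathcal O}_{X,o}$ in which the $x_i$ are coordinates. By Artin approximation [Ar, Theorem 1.10], it has a solution in the henselization that agrees with this one modulo $\mathfrak m^2$.

So an étale neighbourhood of $o$ has étale coordinates $x$ with $I\subset(x^\alpha:w\cdot\alpha\ge1)$. At each point of $V=V(x_1,\dots,x_e)$, the resulting valuation is admissible of cost $\rho_0$. It is therefore optimal, and the point lies over $Z$. By Proposition 5.2(b), after shrinking the neighbourhood, $V$ is the whole preimage of $Z$.

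Take the ideals $(x^\alpha:w\cdot\alpha\ge c)$ on these neighbourhoods, and the unit ideal on $X\setminus Z$. By uniqueness of the optimal valuation, they have the same completed stalks at all points of all overlaps. They descend to the required ideals $\mathcal F^c$.

The last assertion follows from Proposition 5.2(a) over $Z$, and from smoothness of $B_+\to X$ over $X\setminus Z$. ∎

## 6. Proofs of Theorems A and B

Each blow-up increases the dimension of the presentation $U$. The next lemma supplies charts of bounded dimension.

**Lemma 6.1.** Over $\bar k$, an orbifold $\mathcal X=[U/T]$ of dimension at most $n$ is covered by smooth morphisms $W\to\mathcal X$ of relative dimension at most $n$, where the $W$ are schemes.

*Proof.* Let $u\in U$ be a point with scheme-theoretic stabilizer $G$. It is finite and diagonalizable. It acts faithfully on the cotangent space at $u$. Indeed, by linear reductivity, a subgroup acting trivially there acts trivially on $\widehat{\mathcal O}_{U,u}$, hence near $u$, and generic stabilizers are trivial.

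The group $G$ acts trivially on the orbit $T/G$, which is smooth of codimension at most $n$. So the character group of $G$ is generated by at most $n$ elements. By the theory of elementary divisors, $T=T'\times T''$ with $G\subset T'$ and $\dim T'\le n$.

The orbit map $T''\to U$ is an immersion. Choose a smooth locally closed $W\ni u$ whose tangent space is complementary to that of this orbit. After shrinking $W$, the map $T''\times W\to U$ is étale. So $W\to[U/T'']$ is étale, and $W\to\mathcal X$ is smooth of relative dimension $\dim T'$. ∎

**Proof of Theorem A.** First let $k=\bar k$. Call a smooth morphism from a scheme to $\mathcal X$ a *chart* if its relative dimension is at most $n+1$. A chart has dimension at most $2n+1<D$. The fibre product of two charts has dimension at most $3n+2=D$.

By Proposition 4.1(b), the numbers $\rho_P(I)$ and the optimal valuations computed on different charts agree on their fibre product. Apply Theorem 5.3 to a finite disjoint union of charts covering $\mathcal X$. The resulting centre descends to a centre $\mathcal F(I)$ on $\mathcal X$.

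An admissible centre of type $w'$ induces an admissible valuation at each point of its support. Hence $\Phi(w')\ge\rho_0$. If equality holds, these valuations are optimal. The support then lies in that of $\mathcal F(I)$, and the two centres agree along it. This proves (1).

For (2), take charts of $\mathcal Y$ and of $\mathcal X$. Their fibre product over $\mathcal X$ is smooth over both and has dimension at most $D$. So Proposition 4.1(b) applies again.

For (3), use charts $W$ of relative dimension at most $n$, as in Lemma 6.1. The schemes $B_+$ built over them are charts covering $\mathcal X'$. Theorem 5.3 gives $\rho_P(I')>\rho_0$ at all their points, and the minimum is attained by Proposition 5.1. Assertion (4) is Proposition 4.1(d).

For perfect $k$, the centre constructed over $\bar k$ is characterized by completed local rings. It is therefore Galois invariant and descends to $k$. ∎

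**Proof of Theorem B.** Termination follows from Theorem A(3,4), and functoriality from Theorem A(2). Each support lies in the zero locus of the current ideal. The pullback of $I$ is the product of its transform and the ideal of a divisor supported on the exceptional divisors. It remains to prove that these divisors have simple normal crossings. We may assume $k=\bar k$.

We prove the following by induction. On the presentation $U$, the exceptional divisors $E_j$ are smooth with simple normal crossings, and each $E_j$ is fixed pointwise by an element $\iota_j\in T(k)$ of order two.

Let $u\in U$ lie in the support of the next centre. Let $\Gamma$ be generated by the $\iota_j$ with $u\in E_j$. Since $p\ne2$, its action on $\widehat{\mathcal O}_{U,u}$ can be diagonalized. The centre is $T$-invariant. By Lemma 2.2, it is monomial in coordinates $x_i$ that are eigenvectors for $\Gamma$.

Each $\iota_j$ acts nontrivially on the cotangent space of $U$, and trivially on that of $E_j$. So it negates exactly one coordinate $x_{i(j)}$. This coordinate vanishes on $E_j$, and hence defines it.

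Put $x_i'=x_i$ for the coordinates of weight zero. Over $u$, the strict transform of $E_j$ in $B_+$ is $\{x'_{i(j)}=0\}$, and the new divisor is $\{s=0\}$. These divisors are smooth with simple normal crossings.

The element $(\iota_j,1)$ fixes $E_j\times\mathbb G_m$ pointwise, and hence fixes the strict transform of $E_j$. The element $(1,-1)$ fixes $\{s=0\}$ pointwise, because all $Nw_i$ are even. This completes the induction. ∎

## 7. Proof of Theorem C

We use Bergh's theorem [Be, Theorem 1.2 and Definition 2.3] in the following form.

> Let $\mathcal Z$ be a smooth stack of finite type over $k$ with finite inertia, diagonalizable stabilizers and trivial generic stabilizers. Let $E$ be an ordered simple normal crossings divisor on it. There is a sequence $\mathcal Y\to\mathcal Z$ of smooth blow-ups and root constructions such that the coarse space $Y$ of $\mathcal Y$ is smooth. The preimage of $E$ and the exceptional divisors map onto a simple normal crossings divisor of $Y$, and $\mathcal Y\to Y$ is a root stack along that divisor. The construction is functorial for smooth stabilizer-preserving morphisms.

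By functoriality, the sequence is trivial over any open subscheme of $\mathcal Z$ disjoint from $E$.

Each step in Theorem B or in Bergh's theorem is the stack-theoretic Proj of a finitely generated graded algebra on a tame stack. Its coarse space is the Proj of the pushforward algebra. So the induced morphisms of coarse spaces are projective.

**(1)** We may assume that $I$ is proper. Apply Theorem B, and then apply Bergh's theorem with $E$ the exceptional divisor. The coarse space $Y$ is smooth, projective over $X$, and isomorphic to $X$ off $V(I)$. The root stack $\mathcal Y\to Y$ is faithfully flat and $I\mathcal O_{\mathcal Y}$ is invertible. Hence $I\mathcal O_Y$ is invertible. Its zero locus lies in a simple normal crossings divisor.

**(2)** We may assume $Z\ne X$. Let $Z^\circ$ be the smooth locus of $Z$, and put $X^\circ=X\setminus\operatorname{Sing}Z$. Apply Theorem B to the ideal of $Z$.

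The final transform is the unit ideal, so there is a first step whose support $V$ meets the preimage of $X^\circ$. The earlier steps do not change $X^\circ$. The completed ideals at the geometric points of $Z^\circ$ are all isomorphic, so $\rho$ is constant on $Z^\circ$. Therefore $V\cap X^\circ=Z^\circ$.

The closure $\mathcal Z$ of $Z^\circ$ in $V$ is thus a connected component of the smooth stack $V$. Apply Bergh's theorem to $\mathcal Z$ with empty divisor. The coarse space is the required resolution.

**(3)** By Chow's lemma and projective closure, it suffices to treat a projective variety $Z$ of dimension $d\le n-1$. Since $k$ is perfect, $Z$ is birational to a hypersurface in $\mathbb P^{d+1}$. By (2), it is birational to a smooth projective variety $Y$. Apply (1) to the base ideal of $Y\dashrightarrow Z$. The result is a smooth projective variety with a birational morphism to $Z$. ∎
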